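\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\p{\partial}
\def\ep{\epsilon}
\def\om{\omega}
\def\Om{\Omega}
\def\Y{\mathcal Y}
\def\K{\mathcal K}
\def\G{\mathcal G}
\numberwithin{equation}{section}

\begin{document}

\title[Resolution into bound states for Couette]{Resolution into bound states for the Couette flow in the infinite channel}
\author{Claude}
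\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a weak form of soliton resolution for the 2D Euler equations around the Couette flow in $\R\times[-1,1]$. It holds for every vorticity perturbation in $L^1\cap L^\infty$, whatever its size or sign. Every set of times of positive density contains a sequence along which the velocity splits, strongly in $L^2\cap L^\infty$, into infinitely separated bound states. These are recurrent solutions that neither disperse nor mix and that move with a definite mean speed. The strong form, with traveling waves in place of bound states, is false: we construct a compactly supported time-periodic solution. Finally, we prove a rigidity theorem that involves no derivatives. If the total vorticity keeps the sign of the background, every nontrivial traveling wave has negative circulation, and every compactly supported one is even and monotone about a vertical axis.
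\end{abstract}

\maketitle

\section{Introduction}

In an infinite channel, a shear flow can carry vorticity off to infinity, and it can also support vortices that never disperse. We study how these two effects divide an arbitrary perturbation of the Couette flow $(y,0)$ in $\Om=\R\times[-1,1]$.

The total vorticity is $-1+\om$, and the perturbation solves
\begin{equation}\label{eq:euler}
\begin{cases}
\p_t\om+y\p_x\om+u\cdot\nabla\om=0,\qquad \om|_{t=0}=\om_{in},\\
u=(\p_y\psi,-\p_x\psi),\qquad -\Delta\psi=\om,\qquad \psi|_{y=\pm1}=0.
\end{cases}
\end{equation}
A solution always means a Yudovich solution with values in $L^1\cap L^\infty$, defined for all $t\in\R$. A traveling wave is a solution of the form $\om(x-ct,y)$. We address two questions.

\begin{question}\label{q:1}
What remains of the velocity $u(t)$ at large times when nothing is assumed about the size, sign or regularity of $\om_{in}$?
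\end{question}

\begin{question}\label{q:2}
Does what remains consist of traveling waves, and what can such waves look like?
\end{question}

\subsection{Motivation}
Two opposite behaviors are known. Guo and Luo \cite{GL2} proved that $u(t)\to0$ if $0\le\om_{in}\le\ep_0$. Guo, Luo and Qin \cite{GLQ} constructed smooth, compactly supported, nonpositive traveling waves that are arbitrarily small in $W^{s,p}$ for $s<1+\frac1p$, and they excluded small waves for $s>1+\frac1p$. Conservation of energy also gives open sets of data whose velocity does not decay \cite{GL2}, but it does not say what these solutions look like.

For dispersive equations, the soliton resolution conjecture predicts that a general solution is a superposition of the two behaviors. For ideal fluids, the conjectures of Shnirelman and \v Sver\'ak predict that the weak limits of a solution can no longer mix; see \cite{DE}. Our first theorem is a statement of both kinds for \eqref{eq:euler}.

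\subsection{Resolution into bound states}
We write $\tau_ag(x,y)=g(x+a,y)$.

\begin{definition}\label{def:bound}
A nonzero solution $W$ is a \emph{bound state} with speed $c$ if there is a Lipschitz function $\xi$, with $\xi(0)=0$ and $\xi(t)/t\to c$ as $t\to\pm\infty$, such that the following hold for $\widetilde W(t)=\tau_{\xi(t)}W(t)$.
\begin{enumerate}[(B1)]
\item \emph{Recurrence:} $\widetilde W(t)\to W(0)$ in $L^1$ along a sequence $t\to+\infty$ and along a sequence $t\to-\infty$.
\item \emph{No dispersion or mixing:} for every $\eta>0$ there is a compact set $\mathcal C\subset L^1$ such that $\{t:\widetilde W(t)\in\mathcal C\}$ has lower density at least $1-\eta$ in both time directions.
\item \emph{Common speed:} almost every particle starting in $\{W(0)\ne0\}$ has horizontal position $ct+o(|t|)$ as $t\to\pm\infty$.
\end{enumerate}
\end{definition}

\begin{definition}\label{def:resolve}
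Let $(W_j)$ be an at most countable, possibly empty, family of nonzero solutions with velocities $U_j$. A solution $\om$ \emph{resolves into $(W_j)$ along $t_n\to\infty$} if there are centers $x_j^n$ such that
\[
|x_i^n-x_j^n|\to\infty\quad(i\ne j),\qquad \tau_{x_j^n}\om(t_n)\overset{*}{\rightharpoonup}W_j(0),
\]
and, for every $L>0$,
\begin{equation}\label{eq:resolve}
\lim_{J\to\infty}\limsup_{n\to\infty}\sup_{|s|\le L}
\Big\|u(t_n+s)-\sum_{j\le J}\tau_{-x_j^n}U_j(s)\Big\|_{L^2\cap L^\infty}=0.
\end{equation}
\end{definition}

In this situation $\|u(t_n)\|_{L^2}^2\to\sum_j\|U_j(0)\|_{L^2}^2$, so the $W_j$ carry all the kinetic energy of the perturbation. We say that a measurable set $A\subset[0,\infty)$ has \emph{positive density} if $|A\cap I_n|\ge\eta|I_n|$ for some $\eta>0$ and some intervals $I_n$ with $|I_n|\to\infty$.

\begin{theorem}[Resolution]\label{thm:res}
Let $\om_{in}\in L^1\cap L^\infty(\Om)$.
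\begin{enumerate}[(i)]
\item Every set of positive density contains a sequence of times along which $\om$ resolves into bound states.
\item Along some sequence of times, $\om$ resolves into solutions whose entire orbits are precompact in $L^1$ modulo horizontal translations.
\end{enumerate}
\end{theorem}

It follows that bound states are the only obstruction to inviscid damping in time average.

\begin{corollary}\label{cor:damp}
For every $\om_{in}\in L^1\cap L^\infty(\Om)$, exactly one of the following holds.
\begin{enumerate}[(a)]
\item $\displaystyle\lim_{T\to\infty}\sup_{t_0\ge0}\frac1T\int_{t_0}^{t_0+T}\|u(t)\|_{L^2}^2\,dt=0$.
\item There are $t_n\to\infty$, $x_n\in\R$ and a bound state $W$ with $\tau_{x_n}\om(t_n)\overset{*}{\rightharpoonup}W(0)$.
\end{enumerate}
\end{corollary}

The class of bound states cannot be reduced to traveling waves.

\begin{theorem}[Flexibility]\label{thm:flex}
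Equation \eqref{eq:euler} has a nonstationary time-periodic solution supported in a fixed compact set. It does not resolve into traveling waves along any sequence of times.
\end{theorem}

\begin{remark}
These results have the following limits.
\begin{itemize}
\item Theorem \ref{thm:res} does not cover every sequence $t_n\to\infty$. In particular, it does not rule out collisions at increasingly sparse times. Its proof is by compactness and gives no rate.
\item We do not classify all bound states.
\item The solution in Theorem \ref{thm:flex} is not small. Whether small perturbations resolve into traveling waves is left open.
\end{itemize}
\end{remark}

\subsection{Rigidity of traveling waves}
The rigidity theorems of \cite{GLQ} need more than one derivative of $\om$. A pointwise upper bound is already enough to fix the sign and the shape of a wave.

\begin{theorem}[Rigidity: sign]\label{thm:sign}
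Let $\om\in L^1\cap L^\infty(\Om)$ be the profile of a nonzero traveling wave with speed $c\in\R$, and suppose that $\om<1$ a.e. Then
\[
\psi\le0\quad\text{in }\Om,\qquad \int_\Om\om\,dz<0.
\]
\end{theorem}

\begin{theorem}[Rigidity: symmetry]\label{thm:sym}
If in addition $\om$ has compact support, then $\psi<0$ in the interior of $\Om$. After a horizontal translation, $\om$ and $\psi$ are even in $x$, and $x\,\p_x\psi\ge0$.
\end{theorem}

\begin{remark}
Here $\om$ may change sign, be discontinuous and be arbitrarily negative. No global relation between the vorticity and the stream function is assumed. Theorem \ref{thm:sign} shows that the regularity threshold of \cite{GLQ} disappears for perturbations of zero circulation, where rigidity holds in the whole open unit ball of $L^\infty$. Theorem \ref{thm:sym} excludes waves made of several vortices side by side.
\end{remark}

\subsection{Related results}

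\subsubsection*{Inviscid damping and coherent structures}
In periodic geometries, small Gevrey perturbations of the Couette flow converge to shear flows \cite{BM,IJ}, while nonshear steady states exist nearby in $H^s$ for $s<3/2$ \cite{LZ}. In the infinite channel, local decay for shears without interior stagnation was proved in \cite{GL1}, and global decay for small nonnegative perturbations of the Couette flow in \cite{GL2}. We know of no earlier description of general solutions of \eqref{eq:euler}.

\subsubsection*{Weak limits and soliton resolution}
In a bounded domain, \v Sver\'ak \cite{Sv} showed that every solution has a weak limit with precompact orbit, by minimizing the enstrophy over the limit set; see also \cite{GSV,DE}. Theorem \ref{thm:res}(ii) adapts his argument so that it treats all profiles at once. It is also close in spirit to \cite{DKM}. For Schr\"odinger equations, weak and statistical forms of soliton resolution are due to Tao \cite{Tao} and Chatterjee \cite{Ch}. Corollary \ref{cor:damp} is a nonlinear analogue of the RAGE theorem of scattering theory.

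\subsubsection*{Classification of steady flows}
Hamel and Nadirashvili \cite{HN} proved that steady flows in a strip with speed bounded away from zero are shears. Radial symmetry of compactly supported steady vorticity of one sign was proved by continuous Steiner symmetrization in \cite{GPSY}. Like \cite{WZ,FWZ}, we apply Brock's symmetrization \cite{Br} to the stream function. This requires a stream function of one sign, which Theorem \ref{thm:sign} provides.

\subsection{Main ideas of the proof}

\subsubsection*{Resolution via the flow seen from a particle}
A fixed observer misses every vortex that drifts away. We therefore observe the solution from a fluid particle chosen with weight $|\om|$, a device borrowed from the theory of random media. Since $|\om|$ is transported, time averages of these observations converge to an invariant measure. Poincar\'e recurrence gives returns in the weak topology, and conservation of the $L^1$ and $L^2$ norms makes them strong. Any region where the velocity is not small contains a definite amount of vorticity, so no profile is missed.

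\subsubsection*{Flexibility via a stagnant core}
A constrained minimization produces a steady vortex whose core is at rest. Inside the core we place a small radial vortex carried by a rigid rotation. This way of gluing radial vortices comes from \cite{CF,EPT}.

\subsubsection*{Rigidity via horizontal chords}
If $\om<1$, the stream function in the moving frame, suitably signed, is superharmonic. A point at which it is minimal along a horizontal ray to infinity cannot lie on a regular closed streamline, and so $\om$ vanishes at almost all such points. The maximum principle only needs the equation there. The same geometry shows that $\om$ takes equal values at the two ends of almost every horizontal chord of a superlevel set. Symmetrization therefore leaves the energy unchanged to first order.

\subsection{Organization of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} contains the functional setting and the tools used later.
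\item Section \ref{sec:res} proves Theorem \ref{thm:res} and Corollary \ref{cor:damp}.
\item Section \ref{sec:flex} proves Theorem \ref{thm:flex}.
\item Section \ref{sec:rigid} proves Theorems \ref{thm:sign} and \ref{thm:sym}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Points of $\Om$ are written $z=(x,y)$, and the lines $y=\pm1$ are called the walls. Functions on $\Om$ are extended by zero to $\R^2$ when needed. The reflection in the line $x=\lambda$ is $\mathsf r_\lambda(x,y)=(2\lambda-x,y)$.

\subsection{Function spaces}
Fix $M>0$ and let
\[
\Y=\{g:\|g\|_{L^1}\le M,\ \|g\|_{L^\infty}\le M\},\qquad N(g)=\|g\|_{L^1}+\|g\|_{L^2}^2.
\]
With the weak-$*$ topology of $L^\infty$, the set $\Y$ is a compact metrizable space. Convergence and distance in $\Y$ refer to this topology. Both terms of $N$ are lower semicontinuous on $\Y$.

\begin{lemma}\label{lem:strong}
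If $g_n\to g$ in $\Y$ and $N(g_n)\to N(g)$, then $g_n\to g$ in $L^1$.
\end{lemma}
\begin{proof}
By lower semicontinuity, each of the two norms converges. Convergence of the $L^2$ norms gives strong convergence in $L^2$, hence in $L^1_{loc}$. Convergence of the $L^1$ norms then makes the tails uniformly small.
\end{proof}

\subsection{The Biot--Savart law and the Euler flow}
Write $\psi=\G\om$ and $u=\K\om$. The kernel of $\K$ is bounded by $Ce^{-|x-x'|}/|z-z'|$. We use the following standard facts; see \cite{GL1,GL2}. For $1\le p\le\infty$,
\begin{equation}\label{eq:BS}
\|\K g\|_{L^p}\lesssim\|g\|_{L^p},\qquad
\|\K g\|_{L^\infty}\lesssim\|g\|_{L^1}^{1/2}\|g\|_{L^\infty}^{1/2}.
\end{equation}
The field $\K g$ is log-Lipschitz, uniformly for $g\in\Y$. Thus $g_n\to g$ in $\Y$ implies $\K g_n\to\K g$ locally uniformly. For $g\in\Y$ we have $\G g\in W^{2,p}(\Om)$ for $1<p<\infty$, and $\G g,\nabla\G g\to0$ as $|x|\to\infty$. If $g$ has compact support, then $|\G g|\le Ce^{-|x|}$.

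Each $g\in\Y$ generates a unique solution $S_tg=g\circ(Z_t^g)^{-1}$, where $Z^g_t$ is the area-preserving flow of the total velocity. The group $S_t$ preserves $\Y$ and $N$, and it commutes with $\tau_a$.

\begin{lemma}\label{lem:cont}
The map $(t,g,z)\mapsto(S_tg,Z_t^g(z))$ is continuous from $\R\times\Y\times\Om$ to $\Y\times\Om$.
\end{lemma}
\begin{proof}
Let $g_n\to g$. The velocities are uniformly bounded and uniformly log-Lipschitz. Along a subsequence, the flows and their inverses therefore converge locally uniformly to area-preserving maps $Z_t$ and $Z_t^{-1}$. It follows that $S_{t_n}g_n\to g\circ Z_t^{-1}$ in $\Y$ whenever $t_n\to t$, so the velocities converge locally uniformly. Hence $g\circ Z_t^{-1}$ is a solution with flow $Z_t$. Uniqueness identifies the limit.
\end{proof}

\subsection{Technical lemmas}
The first lemma is a form of concentration-compactness \cite{Li}.

\begin{lemma}[Profiles]\label{lem:prof}
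Every sequence in $\Y$ has a subsequence $g_n$ for which there are at most countably many nonzero $h_j\in\Y$, and centers $x_j^n$, with the following properties.
\begin{enumerate}[(a)]
\item $|x_i^n-x_j^n|\to\infty$ for $i\neq j$, and $\tau_{x_j^n}g_n\to h_j$ in $\Y$.
\item $\sum_j\|h_j\|_{L^1}\le M$ and $\sum_jN(h_j)\le\liminf N(g_n)$.
\item $\tau_{a_n}g_n\to0$ in $\Y$ along any subsequence on which $|a_n-x_j^n|\to\infty$ for every $j$.
\item The remainder $r_n^J(s)=S_sg_n-\sum_{j\le J}\tau_{-x_j^n}S_sh_j$ satisfies, for every $L>0$,
\[
\lim_{J\to\infty}\limsup_{n\to\infty}\sup_{|s|\le L}\|\K r_n^J(s)\|_{L^2\cap L^\infty}=0.
\]
\end{enumerate}
For each $s$, the sequence $S_sg_n$ has the profiles $S_sh_j$, with the same centers.
\end{lemma}
\begin{proof}
Suppose that $J$ centers have been chosen. Consider the limits $h$ of $\tau_{a_n}g_n$ along subsequences on which $a_n$ diverges from all these centers, and let $\beta_J$ be the supremum of $\|h\|_{L^1}$. If $\beta_J=0$, stop. Otherwise pass to a subsequence giving a limit $h_{J+1}$ with $\|h_{J+1}\|_{L^1}\ge\beta_J/2$. A diagonal subsequence satisfies (a). Lower semicontinuity on disjoint windows gives (b). Hence $\beta_J\to0$, which gives (c).

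For (d), take any $|s_n|\le L$ and $a_n\in\R$. Along a subsequence, $s_n\to s$ and each $a_n-x_j^n$ converges in $[-\infty,\infty]$. At most one of these limits is finite. By (a), (c) and Lemma \ref{lem:cont}, the sequence $\tau_{a_n}r_n^J(s_n)$ converges weakly-$*$ either to zero or to a translate of $S_sh_j$ with $j>J$. The velocities converge locally uniformly, so \eqref{eq:BS} gives
\[
\limsup_n\sup_{|s|\le L}\|\K r_n^J(s)\|_{L^\infty}\lesssim M^{1/2}\sup_{j>J}\|h_j\|_{L^1}^{1/2}.
\]
Since $\|\K r_n^J(s)\|_{L^1}\lesssim M$, interpolation gives the $L^2$ bound. The last assertion follows from Lemma \ref{lem:cont}.
\end{proof}

The next lemma gives unique continuation for a discontinuous nonlinearity.

\begin{lemma}\label{lem:ucp}
Let $p>2$, and let $\Phi_1,\Phi_2\in W^{2,p}$ solve $-\Delta\Phi_i=H(\Phi_i)$ near $z_0$, where $H$ is bounded and Borel. Suppose that $\nabla\Phi_1(z_0)\ne0$ and that $\Phi_1=\Phi_2$ on an open set whose closure contains $z_0$. Then $\Phi_1=\Phi_2$ near $z_0$.
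\end{lemma}
\begin{proof}
The values and the gradients agree at $z_0$. After a rotation, $\p_y\Phi_i(z_0)>0$. Define $Y_i(x,s)$ by $\Phi_i(x,Y_i(x,s))=s$. The chain rule gives
\[
\p_x\Big(\frac{\p_xY_i}{\p_sY_i}\Big)-\p_s\Big(\frac{1+(\p_xY_i)^2}{2(\p_sY_i)^2}\Big)=H(s).
\]
The left side is $\Div\big((\nabla\mathcal L)(\nabla Y_i)\big)$, where $\mathcal L(\alpha,\beta)=(1+\alpha^2)/(2\beta)$. The Hessian of $\mathcal L$ is positive definite for $\beta>0$. On a small disc, $w=Y_1-Y_2$ therefore solves $\Div(\mathsf A\nabla w)=0$ with $\mathsf A$ symmetric, bounded and uniformly elliptic. In two dimensions, a solution of such an equation that vanishes on an open set vanishes identically \cite{Al}.
\end{proof}

Finally, we recall Brock's continuous Steiner symmetrization. It assigns to each set $D\subset\R$ of finite measure a family $D^t$, $t\ge0$. It preserves measure and inclusion, and
\[
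(m-l,m+l)^t=(e^{-t}m-l,\ e^{-t}m+l).
\]
For $0\le v\in H^1(\R^2)$, the function $v^t$ is defined, up to null sets, by $\{v^t(\cdot,y)>\sigma\}=\{v(\cdot,y)>\sigma\}^t$. In particular, the operation commutes with truncation.

\begin{proposition}[{\cite[Theorems 3.2 and 6.2]{Br}}]\label{prop:brock}
If $0\le v\in H^1(\R^2)$, then $v^t\in H^1(\R^2)$ and $\|\nabla v^t\|_{L^2}\le\|\nabla v\|_{L^2}$.

Suppose also that $v$ is continuous, compactly supported and $C^1$ on $\{0<v<\sup v\}$, and that
\[
\|\nabla v\|_{L^2}^2-\|\nabla v^t\|_{L^2}^2=o(t)\qquad\text{as }t\to0^+.
\]
Let $v(a,y)>0$ and $\p_xv(a,y)>0$, and let $b>a$ be the first point with $v(b,y)=v(a,y)$. Then
\[
\p_xv(b,y)=-\p_xv(a,y),\qquad\p_yv(b,y)=\p_yv(a,y).
\]
\end{proposition}

\section{Resolution into bound states}\label{sec:res}

Throughout this section, $M$ is chosen so that $\om_{in}\in\Y$.

\subsection{The flow seen from a particle}
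Let $P=\Y\times[-1,1]$. A point $(g,y)\in P$ stands for the vorticity $g$ with a marked particle at $(0,y)$. Writing $Z_t^g(0,y)=(\xi(t),\upsilon(t))$, we define
\[
\Theta_t(g,y)=\big(\tau_{\xi(t)}S_tg,\ \upsilon(t)\big).
\]
By Lemma \ref{lem:cont}, this is a continuous flow on the compact metric space $P$. Theorem \ref{thm:res}(i) rests on the following description of its invariant measures.

\begin{proposition}\label{prop:inv}
Let $\nu$ be a finite $\Theta$-invariant Borel measure on $P$. For $\nu$-a.e.\ $(g,y)$, either $g=0$ or $t\mapsto S_tg$ is a bound state.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:res}(i) assuming Proposition \ref{prop:inv}]
Let $|A\cap I_n|\ge\eta|I_n|$ with $|I_n|\to\infty$.

\medskip\noindent\textbf{Step 1. An invariant measure.}
Let $\mu_t$ be the image of $|\om(t,z)|\,dz$ under the map $(x,y)\mapsto(\tau_x\om(t),y)\in P$. Its mass is at most $M$. If a particle is at $(x,y)$ at time $t$ and at $(x',y')$ at time $t+s$, then
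\[
\Theta_s(\tau_x\om(t),y)=(\tau_{x'}\om(t+s),y').
\]
Since $|\om|\,dz$ is transported, $(\Theta_s)_\#\mu_t=\mu_{t+s}$. The averages $\nu_n=|I_n|^{-1}\int_{I_n}\mu_t\,dt$ thus satisfy
\[
\|(\Theta_s)_\#\nu_n-\nu_n\|_{TV}\le2M|s|/|I_n|.
\]
After passing to a subsequence, $\nu_n$ converges weakly to an invariant measure $\nu$.

\medskip\noindent\textbf{Step 2. Choice of the times.}
By inner regularity, for each $i\ge1$ there is a compact set $K_i\subset P$, all of whose points satisfy the conclusion of Proposition \ref{prop:inv}, with $\nu(P\setminus K_i)<\eta4^{-i-1}$. Let $\mathcal C_i$ be its projection to $\Y$, and set
\[
F_{i,k}=\{(g,y)\in P:\dist(g,\mathcal C_i)\ge1/k\}.
\]
This set is closed and disjoint from $K_i$. We can therefore choose $n_k\ge k$ such that $\nu_{n_k}(F_{i,k})<\eta4^{-i-1}$ for all $i\le k$.

By Chebyshev's inequality, the times $t\in I_{n_k}$ at which $\mu_t(F_{i,k})>2^{-i}$ for some $i\le k$ have measure at most $\eta|I_{n_k}|/4$. Hence there is $t_k\in A$ with $t_k\ge\eta|I_{n_k}|/2$ and
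\begin{equation}\label{eq:good}
\mu_{t_k}(F_{i,k})\le2^{-i}\qquad\text{for all }i\le k.
\end{equation}

\medskip\noindent\textbf{Step 3. Identification of the profiles.}
Apply Lemma \ref{lem:prof} to $\om(t_k)$. Along a subsequence, $\om$ resolves into the solutions $S_th_j$. Fix $j$, and choose $i$ and $R$ with $\int_{|x|\le R}|h_j|>2^{-i}$. By lower semicontinuity,
\[
\int_{|x-x_j^k|\le R}|\om(t_k)|\,dz>2^{-i}\qquad\text{for large }k.
\]
By \eqref{eq:good}, there is $a_k\in[-R,R]$ with $\dist(\tau_{x_j^k+a_k}\om(t_k),\mathcal C_i)<1/k$. If $a$ is a limit point of $(a_k)$, then $\tau_ah_j\in\mathcal C_i$. As $h_j\ne0$, the function $\tau_ah_j$ generates a bound state, and so does $h_j$.
\end{proof}

\subsection{Invariant measures}

\begin{proof}[Proof of Proposition \ref{prop:inv}]
We take $\xi$ to be the horizontal position of the marked particle. Then $\widetilde W(t)$ is the first component of $\Theta_t(g,y)$.

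\medskip\noindent\textbf{Step 1. Speed and recurrence.}
We have $\xi'(t)=V(\Theta_t(g,y))$, where $V(g,y)=y+(\K g)^x(0,y)$ is continuous on $P$. By Birkhoff's theorem, for a.e.\ $(g,y)$ the ratio $\xi(t)/t$ has the same limit $c$ as $t\to+\infty$ and as $t\to-\infty$.

By Poincar\'e's theorem, a.e.\ $(g,y)$ is recurrent in $P$ in both time directions. Since $N$ is constant along each orbit, Lemma \ref{lem:strong} shows that these returns take place in $L^1$. This is (B1).

\medskip\noindent\textbf{Step 2. Compactness.}
Lusin's theorem gives increasing compact sets $Q_i\subset P$ such that $N|_{Q_i}$ is continuous and $\nu(P\setminus Q_i)\to0$. By Lemma \ref{lem:strong}, the projection of $Q_i$ to $\Y$ is compact in $L^1$.

By Birkhoff's theorem, a.e.\ orbit spends a fraction $\theta_i$ of its time in $Q_i$, the same in both directions, and $\int\theta_i\,d\nu=\nu(Q_i)$. The functions $\theta_i\le1$ increase with $i$, so $\theta_i\to1$ a.e. This is (B2).

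\medskip\noindent\textbf{Step 3. The other particles.}
On $P\times\Om$ consider the flow
\[
\big((g,y),z\big)\longmapsto\big(\Theta_t(g,y),\ Z_t^g(z)-(\xi(t),0)\big).
\]
For fixed $(g,y)$, its second component sends $|g|\,dz$ to $|\tau_{\xi(t)}S_tg|\,dz$. The flow therefore preserves the finite measure $|g(z)|\,dz\,d\nu(g,y)$.

Let $d(t)$ be the horizontal coordinate of the second component. Its derivative is a bounded continuous function evaluated along the flow. By Birkhoff's theorem, $d(t)/t$ converges a.e.\ as $t\to\pm\infty$. By recurrence, $d(t)$ returns to a bounded set at arbitrarily large positive and negative times, so the limit is zero. Fubini's theorem now gives (B3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:damp}]
The norm $\|u(t)\|_{L^2}$ is bounded. If (a) fails, then $\{t\ge0:\|u(t)\|_{L^2}\ge\delta\}$ has positive density for some $\delta>0$. By \eqref{eq:resolve}, the family given by Theorem \ref{thm:res}(i) for this set is not empty. Hence (b) holds.

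Conversely, assume (b), and let $U$ be the velocity of $W$. Take the compact set $\mathcal C$ from (B2) with $\eta=\frac12$. On $\{g\in\mathcal C\cap\Y:\|g\|_{L^1}=\|W(0)\|_{L^1}\}$, the function $\|\K g\|^2_{L^2}$ has a positive minimum $\delta$. By Lemma \ref{lem:cont} and Fatou's lemma,
\[
\liminf_{n\to\infty}\frac1T\int_{t_n}^{t_n+T}\|u\|_{L^2}^2\,dt\ge\frac1T\int_0^T\|U\|_{L^2}^2\,dt\ge\frac\delta3
\]
for all large $T$. Hence (a) fails.
\end{proof}

\subsection{Precompact orbits}
We minimize $\sum_jN(h_j)^2$ over all sequences of times. This quantity drops whenever a profile splits, disperses or mixes.

\begin{proof}[Proof of Theorem \ref{thm:res}(ii)]
\textbf{Step 1. Approximating functionals.}
Let $\varrho_k$ be standard mollifiers on $\R^2$, and put
\[
e_k(g)=|\varrho_k*g|+|\varrho_k*g|^2,\qquad
\Lambda_k(g)=\iint_{|x-x'|\le k}e_k(g)(z)\,e_k(g)(z')\,dz\,dz'.
\]
Then $\Lambda_k(g)\le N(g)^2$, and $\Lambda_k(g)\to N(g)^2$ as $k\to\infty$. We claim that, in the setting of Lemma \ref{lem:prof},
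\begin{equation}\label{eq:additive}
\lim_{n\to\infty}\Lambda_k(g_n)=\sum_j\Lambda_k(h_j)\qquad\text{for each }k.
\end{equation}
To see this, write $\Lambda_k(g)=\int e_k(g)(z)\,m_k(\tau_xg)\,dz$, where $m_k(g)=\int_{|x'|\le k}e_k(g)\,dz'$. The function $m_k$ is continuous on $\Y$ and bounded by $N$. On each window $|x-x_j^n|\le R$ with $j\le J$, the recentered integrand converges uniformly. Outside these windows, Lemma \ref{lem:prof}(a),(c) give
\[
\limsup_n\sup_x m_k(\tau_xg_n)\le\sup_{j>J}N(h_j)+\max_{j\le J}\sup_{|a|\ge R}m_k(\tau_ah_j).
\]
The right side tends to zero as $R\to\infty$ and then $J\to\infty$. Since $\int e_k(g_n)\le M+M^2$, the claim follows.

\medskip\noindent\textbf{Step 2. A minimizing sequence.}
Define the monotone limit
\[
\Lambda_*=\lim_{m\to\infty}\ \inf_{t\ge m}\ \max_{k\le m}\Lambda_k(\om(t)).
\]
Choose $t_n\ge n$ with $\max_{k\le n}\Lambda_k(\om(t_n))\le\Lambda_*+1/n$. Along a subsequence, $\om$ resolves into the solutions $S_th_j$ given by Lemma \ref{lem:prof}. By \eqref{eq:additive} and Fatou's lemma,
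\[
\sum_jN(h_j)^2\le\Lambda_*.
\]

\medskip\noindent\textbf{Step 3. Compactness of each orbit.}
Fix $i$ and any sequence $s_l\in\R$. After passing to a subsequence, $S_{s_l}h_i$ has profiles $h'_q$, with $\sum_qN(h_q')\le N(h_i)$. For fixed $k$ and $l$, \eqref{eq:additive} gives
\[
\lim_{n\to\infty}\Lambda_k(\om(t_n+s_l))=\sum_j\Lambda_k(S_{s_l}h_j)\le\Lambda_*-N(h_i)^2+\Lambda_k(S_{s_l}h_i).
\]
Take the maximum over $k\le m$ and let $l\to\infty$. Using \eqref{eq:additive} again, we get
\[
\inf_{t\ge m}\max_{k\le m}\Lambda_k(\om(t))\le\Lambda_*-N(h_i)^2+\sum_qN(h'_q)^2.
\]
Letting $m\to\infty$ yields $N(h_i)^2\le\sum_qN(h'_q)^2$. Since $\sum_qN(h_q')\le N(h_i)$, there is exactly one profile $h_1'$, and $N(h_1')=N(h_i)$. By Lemma \ref{lem:strong}, translates of $S_{s_l}h_i$ converge in $L^1$.
\end{proof}

\section{Flexibility: a vortex with a stagnant core}\label{sec:flex}

\subsection{The variational construction}

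\begin{proposition}\label{prop:core}
There is a compactly supported steady solution $\om_*\in L^\infty(\Om)$ whose total velocity vanishes on a disc $B_\rho$ centered at the origin.
\end{proposition}
\begin{proof}
Let $1<b\le2$. Choose a smooth function $H$ with $H=0$ on $(-\infty,1]$, $H=1$ on $[b,\infty)$ and $H'>0$ on $(1,b)$. For $\phi\in H_0^1(\Om)$ write $\Phi=\phi-y^2/2$. We minimize
\[
\mathcal E(\phi)=\frac12\int_\Om|\nabla\phi|^2+\int_\Om(\Phi-b)_+
\qquad\text{subject to}\qquad\int_\Om H(\Phi)\ge1.
\]
Testing with a fixed function such that $\Phi\ge2$ on a set of area one shows that the infimum is less than a constant $C_0$ independent of $b$.

\medskip\noindent\textbf{Step 1. Existence.}
We may assume that $\phi\ge0$. Steiner symmetrization of $\phi$ in $x$ preserves the constraint and does not increase $\mathcal E$. The same holds for Steiner symmetrization in $y$ of $w=\Phi+\frac12$. Indeed, $w$ is nonnegative, vanishes on the walls, and satisfies
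\[
\int_{-1}^1|\nabla\phi|^2\,dy=\int_{-1}^1\big(|\nabla w|^2-2w\big)\,dy+\frac23.
\]
The second operation preserves order, so it keeps the symmetry produced by the first. We may thus take a minimizing sequence for which $\Phi$ is a nonincreasing function of $|x|$ and of $|y|$.

A vertical line that meets $\{\Phi>1\}$ has $\int|\p_y\phi|^2dy\ge2$. Hence
\begin{equation}\label{eq:length}
\{\Phi>1\}\subset\{|x|\le C_0\}.
\end{equation}
Rellich's theorem then gives a minimizer with the same monotonicity properties.

\medskip\noindent\textbf{Step 2. The Euler--Lagrange equation.}
The functional $\mathcal E$ is convex and continuous. The constraint is $C^1$, and its derivative $H'(\Phi)$ is not zero, because $\Phi$ passes continuously from $-\frac12$ to values above $1$ on a set of vertical lines of positive measure. The multiplier rule gives $\gamma\ge0$ and a function $\theta$ such that
\[
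-\Delta\phi=\gamma H'(\Phi)-\theta,\qquad 1_{\{\Phi>b\}}\le\theta\le1_{\{\Phi\ge b\}}.
\]
The right side is bounded and has compact support, so $\phi\in W^{2,p}\cap C^1$ for all $1<p<\infty$.

On the bounded open set $\{\Phi>b\}$ the function $\Phi$ is harmonic, so this set is empty. Moreover $\Delta\Phi=0$ a.e.\ on $\{\Phi=b\}$. Therefore
\begin{equation}\label{eq:EL}
-\Delta\Phi=\big(1+\gamma H'(\Phi)\big)1_{\{\Phi<b\}}.
\end{equation}
Set $\om_*=\Delta\phi$. Its total velocity is $(-\p_y\Phi,\p_x\Phi)$. By \eqref{eq:EL}, $\om_*$ is a function of $\Phi$, and hence it is steady.

\medskip\noindent\textbf{Step 3. The core.}
Put $r=1/(8(C_0+1))$. The set $\{\Phi>1\}$ contains the point $(r,r)$. Otherwise, by monotonicity, it would lie in $\{|x|\le r\}\cup\{|y|\le r\}$, and by \eqref{eq:length} its area would be at most $\frac12$, contrary to the constraint. Thus $\Phi>1$ on $B_r$.

Choose $b<1+r^2/4$. If $\{\Phi=b\}$ were null, \eqref{eq:EL} would give $-\Delta\Phi\ge1$, and so $\Phi(0)\ge1+r^2/4>b$. This is impossible. Hence $\{\Phi=b\}$ has positive measure, and by monotonicity it contains a disc $B_\rho$.
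\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:flex}]
Let $v_0$ and $v_1\neq0$ be smooth circular velocity fields, compactly supported in $B_\rho$ and $B_{\rho/8}$ respectively, with $v_0=(-y,x)$ on $B_{\rho/2}$. Put
\[
v(t,z)=v_0(z)+v_1(z-\zeta(t)),\qquad\zeta(t)=\tfrac\rho4(\cos t,\sin t).
\]
The vorticity of $v_0$ is constant on the support of the second term. The vorticity of the second term is radial about $\zeta(t)$, so it is preserved by its own velocity and is carried by the rigid rotation. Thus $v$ solves the Euler equations in $B_\rho$, and it has a compactly supported stream function.

The flow of Proposition \ref{prop:core} is at rest in $B_\rho$. Hence $W(t)=\om_*+\curl v(t)$ solves \eqref{eq:euler}. It is $2\pi$-periodic, nonstationary and supported in a fixed compact set, so it is not a traveling wave.

Every nonzero weak limit of translates of $W(t_n)$ is a translate of some $W(s)$. Also, the $L^2$ norm of the velocity is bounded below, so the family in Definition \ref{def:resolve} cannot be empty. Hence $W$ does not resolve into traveling waves.
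\end{proof}

\section{Rigidity: sign and symmetry}\label{sec:rigid}

Let $\om$ be as in Theorem \ref{thm:sign}, and set
\[
f=-\om,\qquad\phi=-\psi,\qquad\Phi=\phi-\tfrac12(y-c)^2.
\]
Then
\begin{equation}\label{eq:super}
-\Delta\phi=f,\qquad-\Delta\Phi=1+f>0\quad\text{a.e.}
\end{equation}
In the moving frame the velocity is $(-\p_y\Phi,\p_x\Phi)$. Its flow preserves area, $\Phi$ and $f$.

\subsection{Streamlines and chords}
Let $E$ consist of the critical values of $\Phi$, its two values on the walls, and $0$. This set is closed, because critical points can escape to infinity only with $y\to c$ and $\Phi\to0$. It is null by the Morse--Sard theorem for planar $W^{2,p}$ functions \cite{BKK}. Consequently $\nabla\Phi=0$ a.e.\ on $\Phi^{-1}(E)$. Since $\Delta\Phi=0$ a.e.\ on $\{\nabla\Phi=0\}$, \eqref{eq:super} implies
\begin{equation}\label{eq:null}
|\Phi^{-1}(E)|=0.
\end{equation}

A \emph{streamline} will mean a component of $\{\Phi=s\}$ with $s\notin E$. It is a single orbit of the flow. It is either a closed $C^1$ curve or an unbounded curve whose two ends tend to infinity. By the strong minimum principle,
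\begin{equation}\label{eq:inside}
\Phi>s\ \text{ inside a closed streamline,}\qquad\Phi<s\ \text{ just outside it.}
\end{equation}

Poincar\'e recurrence for the finite invariant measure $|f|\,dz$, together with \eqref{eq:null}, shows that $f=0$ a.e.\ outside the union of the closed streamlines. On this open set, $f$ agrees a.e.\ with its average over the orbit. We modify $f$ on a null set so that it is constant on each closed streamline and zero elsewhere. Near each closed streamline we then have $f=F(\Phi)$ for a bounded Borel function $F$.

A \emph{chord} at level $s$ is a segment $(a,b)\times\{y\}$, where $(a,b)$ is a bounded component of $\{\Phi(\cdot,y)>s\}$. It is \emph{transversal} if $\p_x\Phi(a,y)>0$.

\begin{lemma}\label{lem:chord}
If a chord has level $s\notin E$, then either it lies inside a closed streamline that contains both of its endpoints, or both endpoints lie on unbounded streamlines. In each case $f$ takes the same value at the two endpoints.
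\end{lemma}
\begin{proof}
Suppose that one endpoint lies on a closed streamline $\Gamma$. By \eqref{eq:inside}, the chord starts inside $\Gamma$, and it cannot cross $\Gamma$. The other endpoint has $\Phi=s$, so it also lies on $\Gamma$.
\end{proof}

\subsection{The sign of the stream function}

\begin{proof}[Proof of Theorem \ref{thm:sign}]
\textbf{Step 1. Points visible from infinity.}
Let
\[
\mathcal V=\{(x,y):\phi(x',y)\ge\phi(x,y)\text{ for all }x'\ge x\}.
\]
A horizontal ray starting on a closed streamline eventually leaves the region that the streamline bounds. Just after it does so for the last time, $\Phi$ is below its starting value, by \eqref{eq:inside}. Thus $\mathcal V$ meets no closed streamline, and $f=0$ on $\mathcal V$.

\medskip\noindent\textbf{Step 2. The maximum principle.}
We use the contact set argument of Aleksandrov and Bony \cite{Bo}, with planes tilted in one direction only. Suppose that $\phi$ is negative somewhere. For small $\ep>0$, the function $g=\phi+\ep(1-y^2)$ has a negative minimum $-\mu$. Choose $R\ge1$ with $|\phi|\le\mu/4$ for $|x|\ge R$, and let $Q=[-R,R]\times[-1,1]$. Then $g\ge-\mu/4$ on $\p Q$.

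For each $q\in\R^2$ with $q_1>0$ and $|q|<\mu/(20R)$, let $z_q$ minimize $g(z)-q\cdot z$ over $Q$. We have
\[
\phi(z_q)\le g(z_q)\le-4\mu/5.
\]
Hence $z_q$ is an interior point and $\nabla g(z_q)=q$. To the right of $z_q$ we have $\phi\ge\phi(z_q)$. Inside $Q$ this holds because $q_1>0$, and outside $Q$ it holds by the choice of $R$. So $z_q\in\mathcal V$.

Since $\nabla g\in W^{1,3}(Q)$, it is differentiable a.e.\ and maps null sets to null sets. The points $z_q$ are mapped onto a half-disc, so they do not form a null set. At one of them, therefore, the Hessian of $g$ exists, is nonnegative, and has trace $-f-2\ep=-2\ep$. This contradiction proves that $\phi\ge0$.

\medskip\noindent\textbf{Step 3. The circulation.}
The divergence theorem gives
\[
\int_\Om f\,dz=\int_\R\p_y\phi(x,-1)\,dx-\int_\R\p_y\phi(x,1)\,dx.
\]
By Step 2, $\p_y\phi(x,-1)\ge0\ge\p_y\phi(x,1)$. So $\int f\ge0$, and equality forces $\nabla\phi=0$ on both walls.

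Assume equality. Let $I$ be the set of $y_0\in[-1,1]\setminus\{c\}$ such that $\phi$ and $\nabla\phi$ vanish on the line $y=y_0$. It is relatively closed. If $y_0\in I$, the uniform continuity of $\nabla\phi$ shows that $|\p_y\Phi|$ is bounded below in a strip around that line. The level curves in a thinner strip are then graphs over $\R$, so $f=0$ there. In this strip $\phi$ is harmonic with zero Cauchy data, and hence it vanishes. Thus $I$ is also relatively open.

Each component of $[-1,1]\setminus\{c\}$ contains $1$ or $-1$. It follows that $\phi\equiv0$, a contradiction. Hence $\int\om=-\int f<0$.
\end{proof}

\subsection{Symmetry}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
Let $\supp\om\subset\{|x|<R\}$. The flow carries a neighborhood of any point of an unbounded streamline into $\{|x|>R\}$. Hence $\phi$ is harmonic near every unbounded streamline.

\medskip\noindent\textbf{Step 1. The two ends of the channel.}
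On each half-strip $\{\pm x>R\}$, the function $\phi$ is harmonic and nonnegative. Suppose that it vanishes on one of them. For a.e.\ $y_0$, the half-line at height $y_0$ then lies in an unbounded streamline. By analytic continuation $\phi$ vanishes along this streamline, which is therefore the whole line $y=y_0$. This gives $\phi\equiv0$, a contradiction. Hence
\begin{equation}\label{eq:ends}
\phi>0\qquad\text{for }|x|>R,\ |y|<1.
\end{equation}

Call $\lambda$ an \emph{axis at infinity} if $\phi=\phi\circ\mathsf r_\lambda$ for all large $|x|$. There is at most one. Indeed, two such axes would make $\phi$ periodic for large $x$, which contradicts \eqref{eq:ends} and the decay of $\phi$. By analyticity, $\lambda$ is an axis at infinity as soon as $\phi=\phi\circ\mathsf r_\lambda$ near a point $z$ such that $z$ and $\mathsf r_\lambda z$ lie in opposite half-strips.

\medskip\noindent\textbf{Step 2. The first variation.}
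We claim that
\begin{equation}\label{eq:first}
\int_\Om f(\phi^t-\phi)\,dz=o(t)\qquad\text{as }t\to0^+.
\end{equation}
With $D=D(y,\sigma)=\{\phi(\cdot,y)>\sigma\}$, the left side equals
\[
\int_{-1}^1\int_0^\infty\Big(\int_{D^t}f\,dx-\int_Df\,dx\Big)\,d\sigma\,dy.
\]
Fix $y$. For a.e.\ $\sigma>0$ we have $\sigma-\frac12(y-c)^2\notin E$, and every solution of $\phi(\cdot,y)=\sigma$ is a Lebesgue point of $f(\cdot,y)$ at which $\p_x\phi\ne0$. Here we use Sard's theorem in one variable and the fact that Lipschitz functions map null sets to null sets.

For such $\sigma$, the set $D$ is a union of finitely many intervals $(a_i,b_i)$ with disjoint closures. Let $n(y,\sigma)$ be their number and $m_i$ their midpoints. For small $t$ the intervals move independently. By Lemma \ref{lem:chord},
\[
\frac1t\Big(\int_{D^t}f\,dx-\int_Df\,dx\Big)\longrightarrow\sum_im_i\big(f(a_i,y)-f(b_i,y)\big)=0.
\]

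It remains to dominate this quotient. The set $D^t$ contains each $(a_i,b_i)^t$ and has the same measure as $D$. Since $\phi\le Ce^{-|x|}$, it follows that
\[
|D^t\triangle D|\le2t\sum_i|m_i|\le2t\,n(y,\sigma)\log(C/\sigma).
\]
By the area formula, the integral of $n(y,\sigma)\log(C/\sigma)$ is at most $\int_{\{\phi>0\}}\log(C/\phi)\,|\p_x\phi|\,dz$. Now $\phi\ge0$ and $\nabla\phi\in C^{1/2}$, so
\[
0\le\phi+h\,\p_x\phi+C|h|^{3/2}\qquad\text{for all }h\in\R.
\]
This gives $|\p_x\phi|\lesssim\phi^{1/3}$, and the last integral is finite. Dominated convergence proves \eqref{eq:first}.

\medskip\noindent\textbf{Step 3. Local symmetry.}
Since $\phi^t\in H_0^1(\Om)$, convexity and \eqref{eq:first} give
\[
\|\nabla\phi\|_{L^2}^2-\|\nabla\phi^t\|_{L^2}^2\le-2\int_\Om f(\phi^t-\phi)\,dz=o(t).
\]
For $\delta>0$, the left side is the sum of the corresponding differences for $(\phi-\delta)_+$ and for $\min(\phi,\delta)$. Both are nonnegative, so both are $o(t)$. Apply Proposition \ref{prop:brock} to $(\phi-\delta)_+$ with $\delta$ small. For every transversal chord we obtain
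\[
\p_x\phi(b,y)=-\p_x\phi(a,y),\qquad\p_y\phi(b,y)=\p_y\phi(a,y).
\]
By the implicit function theorem, each point near $(a,y)$ is the left endpoint of a transversal chord whose right endpoint $b$ is a $C^1$ function of that point. The identities above give $\p_ab=-1$ and $\p_yb=0$. Hence, with $\lambda=(a+b)/2$,
\begin{equation}\label{eq:local}
\Phi=\Phi\circ\mathsf r_\lambda\quad\text{near both endpoints of the chord.}
\end{equation}

\medskip\noindent\textbf{Step 4. Propagation along streamlines.}
Let $\Gamma$ and $\Gamma'$ be streamlines that are either equal and closed, or both unbounded. Consider the set of $z\in\Gamma$ such that $\mathsf r_\lambda z\in\Gamma'$ and $\Phi=\Phi\circ\mathsf r_\lambda$ near $z$. It is open in $\Gamma$. It is also closed, by Lemma \ref{lem:ucp}: near a limit point, both functions solve $-\Delta\Phi=1+F(\Phi)$ with the same $F$, where $F=0$ in the unbounded case. So this set is either empty or all of $\Gamma$.

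Together with \eqref{eq:local} and Lemma \ref{lem:chord}, this has two consequences for a transversal chord with level outside $E$ and midpoint $\lambda$.
\begin{itemize}
\item If its endpoints lie on a closed streamline $\Gamma$, then $\mathsf r_\lambda\Gamma=\Gamma$ and $\Phi=\Phi\circ\mathsf r_\lambda$ near $\Gamma$. As $\Gamma$ is bounded, it determines $\lambda$.
\item If its endpoints lie on unbounded streamlines, then $\lambda$ is the axis at infinity.
\end{itemize}
The interior of a closed streamline at level $s$ is a component of $\{\Phi>s\}$. Therefore, for $s\notin E$, \emph{all transversal chords at level $s$ in one component of $\{\Phi>s\}$ have the same midpoint}.

\medskip\noindent\textbf{Step 5. One chord at each level.}
Suppose that $x_1<x_0<x_2$ and
\[
s_*:=\Phi(x_0,y)<\min\{\Phi(x_1,y),\Phi(x_2,y)\}.
\]
We may assume that $x_0$ minimizes $\Phi(\cdot,y)$ on $[x_1,x_2]$. Choose an open interval $I\ni y$ such that $\Phi>s_*$ on $\{x_1,x_2\}\times I$. By \eqref{eq:super}, $\Phi$ has no interior local minimum. Hence $\Phi(x',y')<s_*$ for some $(x',y')\in(x_1,x_2)\times I$.

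Pick a regular value $s\notin E$ of $\Phi(\cdot,y')$ between $\Phi(x',y')$ and $s_*$. Since $\phi\ge0$, we have $s>-\frac12(y'-c)^2$, so the set $\{\Phi(\cdot,y')>s\}$ is bounded. The points $(x_1,y')$ and $(x_2,y')$ thus lie in two disjoint transversal chords. They are joined within $\{\Phi>s\}$ by the path through $(x_1,y)$ and $(x_2,y)$. This contradicts Step 4.

It follows that, for $|y|<1$ and $-\frac12(y-c)^2<s<\max\Phi(\cdot,y)$, the set $\{\Phi(\cdot,y)>s\}$ is a single interval $(a(s),b(s))$. With \eqref{eq:ends}, this shows that $\phi>0$ in the interior of $\Om$.

\medskip\noindent\textbf{Step 6. A single axis.}
The lowest chords on any line have their endpoints in opposite half-strips. By \eqref{eq:local} and Step 1, the axis at infinity exists. We translate it to $x=0$.

Starting from an end of an unbounded streamline, Step 4 shows that $\Phi=\Phi\circ\mathsf r_0$ near that whole streamline. A closed streamline has a transversal chord at its leftmost point, so by Step 4 it too has an axis about which $\Phi$ is symmetric nearby.

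Fix $y$ and a level $s\notin E$ in the range of Step 5. The set $\{\Phi(\cdot,y)=s\}$ consists of two compact intervals, possibly points. Each lies in a streamline, and by Lemma \ref{lem:chord} these streamlines have the same axis $\lambda$. For $s'$ near $s$, the identity $\Phi=\Phi\circ\mathsf r_\lambda$ therefore holds near both endpoints of the chord at level $s'$. Reflecting points just inside these endpoints gives
\[
2\lambda-a(s')\le b(s'),\qquad2\lambda-b(s')\ge a(s').
\]
Thus $a+b$ is locally constant outside $E$.

The Stieltjes measures $da$ and $-db$ are the images under $\Phi(\cdot,y)$ of Lebesgue measure to the left and to the right of a maximum point. By \eqref{eq:null}, for a.e.\ $y$ they give no mass to $E$. For these $y$ the function $a+b$ is constant, and the lowest chords show that the constant is zero. Hence $\phi(\cdot,y)$ is even and nonincreasing in $|x|$. By continuity this holds for every $y$. Since $\psi=-\phi$ and $\om=\Delta\phi$, the theorem follows.
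\end{proof}

\end{document}
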